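\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Opp}{\operatorname{Opp}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Nevo--Zimmer for groups acting on affine buildings]{The Nevo--Zimmer theorem for groups acting on two-dimensional affine buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Nevo--Zimmer structure theorem, in its noncommutative form, for all lattices on irreducible thick two-dimensional affine buildings, including the exotic ones. In particular, an ergodic action of such a lattice that is stationary for a Furstenberg measure either preserves the measure or factors onto a space of vertices at infinity. We also determine all von Neumann algebras between the algebra of the lattice and that of its boundary action.
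\end{abstract}

\maketitle

\section{Introduction}

Throughout, $X$ is a thick, locally finite affine building of type $\widetilde{A}_2$, $\widetilde{C}_2$ or $\widetilde{G}_2$. By a \emph{lattice} on $X$ we mean a group $\Gamma$ of type-preserving automorphisms with finite chamber stabilizers, such that $\sum_c 1/|\Gamma_c|<\infty$, where $c$ runs over the orbits of chambers. The building at infinity of $X$ is a bipartite graph. We write $\Omega_1,\Omega_2$ for its two sets of vertices, $\Omega$ for its set of edges and $\pi_i:\Omega\to\Omega_i$ for the natural maps. These spaces carry the harmonic measure class, and we regard $L^\infty(\Omega_i)$ as a subalgebra of $L^\infty(\Omega)$.

Our main result is the following dichotomy.

\begin{theorem}\label{main thm}
Let $\Gamma$ be a lattice on $X$, acting on a von Neumann algebra $M$ with separable predual so that $M^\Gamma=\mathbb{C}1$. Let $\Phi:M\to L^\infty(\Omega)$ be an equivariant, faithful, normal, unital positive map. Then one of the following holds.
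\begin{enumerate}
\item $\Phi(M)=\mathbb{C}1$.
\item For some $i\in\{1,2\}$ there is an equivariant, unital, normal embedding $\iota:L^\infty(\Omega_i)\to M$ such that $\Phi\circ\iota$ is the inclusion of $L^\infty(\Omega_i)$ in $L^\infty(\Omega)$.
\end{enumerate}
\end{theorem}

For commutative $M$ this is a statement about stationary actions. A generating probability measure $\mu$ on $\Gamma$ is a \emph{Furstenberg measure} if its Poisson boundary is $(\Omega,\nu)$ for some $\nu$ in the harmonic class. Such measures arise by discretizing isotropic random walks on $X$, see \cite{Der}. We write $h_\mu$ for the Furstenberg entropy.

\begin{corollary}\label{stationary coro}
Let $\Gamma$ be a lattice on $X$, $\mu$ a Furstenberg measure and $(Z,\chi)$ an ergodic $\mu$-stationary standard probability space. Either $\chi$ is $\Gamma$-invariant, or there is an equivariant factor map $(Z,\chi)\to(\Omega_i,\pi_{i*}\nu)$ for some $i$. In the second case the action on $Z$ is essentially free and
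$$h_\mu(Z)\geq\min\{h_\mu(\Omega_1),h_\mu(\Omega_2)\}.$$
\end{corollary}

Oppenheim \cite{Opp} proved that cocompact lattices on $X$ have property (T). By a theorem of Nevo \cite{Nevo}, this bounds the non-zero values of the entropy away from zero. Corollary \ref{stationary coro} identifies the smallest non-zero value.

\begin{corollary}\label{factor coro}
Let $\Gamma$ be a lattice on $X$.
\begin{enumerate}
\item The $\Gamma$-invariant von Neumann subalgebras of $L^\infty(\Omega)$ are $\mathbb{C}1$, $L^\infty(\Omega_1)$, $L^\infty(\Omega_2)$ and $L^\infty(\Omega)$.
\item The only von Neumann algebras lying strictly between $L(\Gamma)$ and $L^\infty(\Omega)\rtimes\Gamma$ are $L^\infty(\Omega_1)\rtimes\Gamma$ and $L^\infty(\Omega_2)\rtimes\Gamma$.
\end{enumerate}
\end{corollary}

The dichotomy was discovered by Nevo and Zimmer \cite{NZ} for stationary actions of simple Lie groups of higher rank. Boutonnet and Houdayer \cite{BH} extended it to lattices and to von Neumann algebras, and made it the basis of their results on characters, unitary representations and uniformly recurrent subgroups. Bader, Boutonnet and Houdayer \cite{BBH} proved it, together with the analogue of Corollary \ref{factor coro}(2), for higher rank simple algebraic groups over every local field. These proofs work with an action of the ambient algebraic group and finish with a Gauss map into an algebraic variety.

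Irreducible thick affine buildings of dimension at least three are Bruhat--Tits \cite{Weiss}. In dimension two there are also exotic buildings, for which no ambient algebraic group exists. To our knowledge, Theorem \ref{main thm} is new for every exotic building, even when $M$ is commutative. The closest earlier result is the cocompact case of Corollary \ref{factor coro}(1), the analogue of the factor theorem of Margulis \cite{Mar}. It is due to Bader, Furman and L\'ecureux \cite{BFL} in type $\widetilde{A}_2$ and to L\'ecureux and Witzel \cite{LW} in general. Combined with \cite{Opp}, it shows that the lattices of Titz Mite and Witzel \cite{TMW} are virtually simple. Theorem \ref{main thm} therefore applies to some infinite simple groups. We do not use the factor theorem, but obtain a new proof of it that does not need cocompactness.

The proof of Theorem \ref{main thm} has two parts. Each $\eta\in\Omega_i$ has a tree $T_\eta$ attached to it, and $\Phi$ gives a Radon--Nikodym derivative along every edge of this tree. First, a general criterion (Theorem \ref{descent thm}) shows that these derivatives come from $M$, once they are transported to the tree of a fixed opposite vertex. This replaces the Mautner phenomenon, and like the arguments of \cite{Mar,NZ,BCL,LW} it relies on moving in a singular direction. Second, we color the edges of $T_\eta$ by the values of the derivatives. A combinatorial argument shows that the transported colorings determine a vertex at infinity, unless they are trivial. This replaces the Gauss map.

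\section{Preliminaries}

\subsection{Buildings and lattices}

We refer to \cite{AB} for buildings. We equip $X$ with its CAT(0) metric and its complete apartment system. Let $(W,S)$ be its Coxeter system, $\delta$ the Weyl distance on the set of chambers $\Ch(X)$, and $\Sigma$ the model apartment, with fundamental chamber $c_0$.

The building is regular \cite{ParHecke}: the number $q_w$ of chambers at Weyl distance $w$ from a given chamber depends only on $w$, and $q_w=q_{w^{-1}}$. Put $C=1+\max_{s\in S}q_s$. For a function $f$ on $\Ch(X)$, let
$$(A_wf)(c)=\frac{1}{q_w}\sum_{\delta(c,c')=w}f(c').$$
From now on $\Gamma$ is a fixed lattice on $X$.

\begin{lemma}\label{transport lemma}
Let $f:\Ch(X)\to\mathbb{R}$ be bounded and $\Gamma$-invariant, and let $w\in W$. Then
\begin{equation}\label{transport eq}
\sum_{c\in\Gamma\backslash\Ch(X)}\frac{(A_wf)(c)}{|\Gamma_c|}=\sum_{c\in\Gamma\backslash\Ch(X)}\frac{f(c)}{|\Gamma_c|}.
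\end{equation}
If $f\leq A_wf$ or $f\geq A_wf$, then $f(c)=f(c')$ whenever $\delta(c,c')=w$.
\end{lemma}

\begin{proof}
Both sides of \eqref{transport eq} equal the sum of $q_w^{-1}f(c')/|\Gamma_c\cap\Gamma_{c'}|$ over the orbits of pairs $(c,c')$ with $\delta(c,c')=w$. Hence either inequality forces $f=A_wf$. Then $f^2\leq A_w(f^2)$, and this is an equality for the same reason. So $f$ has mean $f(c)$ and variance zero on $\{c':\delta(c,c')=w\}$.
\end{proof}

A \emph{chart} is a type-preserving isomorphism $\varphi$ from $\Sigma$ onto an apartment of $X$. An \emph{isometry} from a set of chambers of $\Sigma$ to $\Ch(X)$ is a map preserving Weyl distances. Every isometry extends to a chart \cite[Theorem 5.73]{AB}, and the extension is unique on the combinatorial convex hull of the domain.

If $D\subseteq D'$ are non-empty finite convex sets of chambers of $\Sigma$, then all isometries defined on $D$ have the same number of extensions to $D'$. By induction, it suffices to check this when $D'=\conv(D\cup\{d\})$, with $d\notin D$ being $s$-adjacent to some $d_0\in D$. In this case $D$ lies on one side of the wall between $d_0$ and $d$. So $d$ may be sent to any of the $q_s$ chambers that are $s$-adjacent to the image of $d_0$, and this choice determines the extension.

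Consequently, for every chamber $c$ there is a probability measure $P_c$ on the compact space of charts with $\varphi(c_0)=c$, with the following property. For each finite convex $D\ni c_0$, the restriction $\varphi|_D$ is uniformly distributed among the isometries on $D$ that send $c_0$ to $c$. These are examples of the prouniform measures of \cite{BFL,LW}.

\subsection{Shadows and harmonic measures}

The building at infinity $X^\infty$ is a thick generalized $m$-gon with $m\in\{3,4,6\}$, that is, a bipartite graph of diameter $m$ and girth $2m$ with all degrees at least $3$. We identify its edges with their midpoints. The cone topology then makes $\Omega,\Omega_1,\Omega_2$ compact metrizable spaces, and we fix metrics on them.

Let $\sigma$ be a vertex or an edge of the $2m$-cycle $\Sigma^\infty$, and write $-\sigma$ for its antipode. The \emph{shadow} of a chamber $c$ in the direction $\sigma$ is
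$$\Omega(c,\sigma)=\{\varphi(\sigma):\varphi\text{ is a chart with }\varphi(c_0)=c\}.$$
It is the support of the law $P_c^\sigma$ of $\varphi(\sigma)$ under $P_c$. Every simplex at infinity lies in some shadow of $c$ \cite[Theorem 11.63]{AB}. This shadow is determined by the initial direction of the ray from the barycenter of $c$ to the simplex. Hence the shadows of $c$ partition each of $\Omega,\Omega_1,\Omega_2$ into clopen sets.

\begin{lemma}\label{markov lemma}
Let $w\in W$. Assume that for every wall separating $c_0$ from $wc_0$, the closed half-plane containing $wc_0$ has $\sigma$ in its boundary at infinity. Then
$$P_c^\sigma=\frac{1}{q_w}\sum_{\delta(c,c')=w}P_{c'}^{w^{-1}\sigma}.$$
Moreover, if $\delta(c,c')=w$, then each element of $\Omega(c',w^{-1}\sigma)$ equals $\varphi(\sigma)$ for a chart with $\varphi(c_0)=c$ and $\varphi(wc_0)=c'$.
\end{lemma}

\begin{proof}
Let $H$ be the intersection of these half-planes, so that $\varphi|_H$ determines $\varphi(\sigma)$. Every chamber of $H$ is joined to $c_0$ by a minimal gallery through $wc_0$. Let $D\subseteq H$ be convex and contain $wc_0$. It follows that an isometry on $D$ can be extended by $c_0\mapsto c$ exactly when it sends $wc_0$ to some $c'$ with $\delta(c,c')=w$. Taking $D=H$ gives the last assertion.

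For finite $D$, these isometries correspond bijectively to the isometries on $\conv(D\cup\{c_0\})$ that send $c_0$ to $c$. So they are equally likely under $P_c$. Thus $\varphi|_H$ has the law of $(\varphi'\circ w^{-1})|_H$, where $c'$ is chosen uniformly and $\varphi'$ has law $P_{c'}$.
\end{proof}

Let $\nu_c$ be the average of $P_c^\sigma$ over the edges $\sigma$ of $\Sigma^\infty$. By Lemma \ref{markov lemma} with $w=s\in S$, it is equivalent to the sum of the $P_{c'}^\sigma$, where $c'$ runs over the $s$-panel of $c$ and $\sigma$ runs over the edges on the same side of the wall of $s$ as $c_0$. This sum depends only on the panel, so all the $\nu_c$ are equivalent. Their class, and its image on $\Omega_i$, is the \emph{harmonic measure class} (compare \cite{ParSph}). It is $\Gamma$-invariant, and its restriction to any shadow $\Omega(c,\sigma)$ is the class of $P_c^\sigma$.

A \emph{translation towards $\sigma$} is a non-trivial translation $\tau\in W$ whose direction is $\sigma$, if $\sigma$ is a vertex, or is interior to $\sigma$, if $\sigma$ is an edge. Such translations exist for all $\sigma$.

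\begin{lemma}\label{density lemma}
Let $\tau$ be a translation towards $\sigma$. For every chamber $c$ and $n\geq1$,
\begin{equation}\label{markov eq}
P_c^\sigma=\frac{1}{q_{\tau^n}}\sum_{\delta(c,c')=\tau^n}P_{c'}^\sigma .
\end{equation}
The largest diameter of the shadows $\Omega(c',\sigma)$ in this sum tends to $0$ as $n\to\infty$. For every bounded Borel function $f$,
\begin{equation}\label{density eq}
\lim_{n\to\infty}\frac{1}{q_{\tau^n}}\sum_{\delta(c,c')=\tau^n}\int\big|f-P_{c'}^\sigma(f)\big|\,dP_{c'}^\sigma=0 .
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{markov lemma} gives \eqref{markov eq}. It also shows that the elements of $\Omega(c',\sigma)$ come from charts that agree on $\conv(c_0,\tau^nc_0)$. These hulls contain longer and longer initial segments of the ray from the barycenter of $c_0$ to $\sigma$, so the diameters tend to $0$. This proves \eqref{density eq} for continuous $f$. The general case follows by approximation in $L^1(P_c^\sigma)$, using \eqref{markov eq}.
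\end{proof}

In particular, the shadows form a basis of the topology, and the maps $\pi_i$ are continuous and open.

\begin{lemma}\label{intersection lemma}
$L^\infty(\Omega_1)\cap L^\infty(\Omega_2)=\mathbb{C}1$.
\end{lemma}

\begin{proof}
Let $f$ be in the intersection. Then $P_c^\sigma(f)$ takes the same value on adjacent edges $\sigma$ of $\Sigma^\infty$, so it is a function $F(c)$ of $c$ alone. Lemma \ref{markov lemma} gives $F=A_sF$ for all $s\in S$. Thus $(q_s+1)F(c)$ is the sum of $F$ over the $s$-panel of $c$, and $F$ is constant. By \eqref{density eq}, $f$ equals this constant almost everywhere.
\end{proof}

We write $\Opp(\xi)$ for the set of simplices of $X^\infty$ opposite a simplex $\xi$.

\begin{lemma}\label{opposite lemma}
For every vertex $\xi$ of $X^\infty$, almost every vertex of the opposite type lies in $\Opp(\xi)$.
\end{lemma}

\begin{proof}
It is enough to show that $\Opp(\omega)$ is conull in $\Omega$ for every edge $\omega$. Let $W_0$ be the stabilizer of a special vertex of $c_0$ and $w_0$ its longest element. Let $\sigma_0$ be the direction of the sector at this vertex that contains $c_0$. By Lemma \ref{markov lemma},
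\begin{equation}\label{spherical eq}
P_c^{w\sigma_0}=\frac{1}{q_w}\sum_{\delta(c,c')=w}P_{c'}^{\sigma_0}\qquad(w\in W_0).
\end{equation}
Given $c$, there is therefore $c''$ in the $W_0$-residue of $c$ with $\omega\in\Omega(c'',\sigma_0)$. This residue is a thick spherical building, so it has a chamber $c'$ opposite both $c$ and $c''$. By \eqref{spherical eq}, $\omega\in\Omega(c',-\sigma_0)$. Every element of $\Omega(c',\sigma_0)$ is joined to $\omega$ by a geodesic line through the barycenter of $c'$, and so is opposite $\omega$. Hence $P_c^{-\sigma_0}(\Opp(\omega))\geq 1/q_{w_0}$ for all $c$.

Applying \eqref{density eq} to the indicator of $\Opp(\omega)$ improves this to $P_c^{-\sigma_0}(\Opp(\omega))=1$ for all $c$. By \eqref{spherical eq} the same holds for $\sigma_0$, and then for every edge $w\sigma_0$.
\end{proof}

\subsection{Panel trees}

We use the following standard facts, see \cite[Chapter 11]{Weiss}. For a vertex $\eta$ of $X^\infty$, let $T_\eta$ be the set of geodesic rays to $\eta$, where two rays are identified if they share a subray. Let $\pr_\eta:X\to T_\eta$ be the natural map. Then $T_\eta$ is a biregular tree with degrees between $3$ and $C$. If $\varphi$ is a chart with $\varphi(v)=\eta$, then $\pr_\eta\circ\varphi$ maps $\Sigma$ onto a line, and maps the strips between consecutive walls parallel to $v$ onto edges. The ends of $T_\eta$ are identified with the edges of $X^\infty$ at $\eta$, and so with the neighbors of $\eta$.

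If $\xi$ is opposite $\eta$, then each point of $T_\xi$, and each point of $T_\eta$, is represented by a unique geodesic line from $\xi$ to $\eta$. This gives an isomorphism $[\xi,\eta]:T_\xi\to T_\eta$, called a \emph{perspectivity}. On ends, it sends a neighbor of $\xi$ to the unique neighbor of $\eta$ at distance $m-2$ from it.

Fix $i\in\{1,2\}$. Let $\sigma$ be an edge of $\Sigma^\infty$ and $v$ its vertex of type $i$. For $\eta\in\Omega(c,v)$, let $e_{c,\sigma}(\eta)$ be the edge of $T_\eta$ containing $\pr_\eta(c)$, oriented towards the side of $\sigma$. The ends beyond this edge are the elements of $\Omega(c,\sigma)$ that contain $\eta$. Every oriented edge of $T_\eta$ has this form. If $\tau$ is a translation towards $v$ and $\delta(c,c')=\tau$, then the last part of Lemma \ref{markov lemma} gives
\begin{equation}\label{edge eq}
e_{c',\sigma}=e_{c,\sigma}\quad\text{on }\Omega(c',v)\subseteq\Omega(c,v).
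\end{equation}

\begin{lemma}\label{perspectivity lemma}
Let $\xi$ be a vertex of the type opposite to $i$ and $e$ an oriented edge of $T_\xi$. For $\eta\in\Opp(\xi)$ put $e^\xi(\eta)=[\xi,\eta](e)$. There are $\sigma,v$ as above and chambers $c_1,c_2,\dots$ such that the shadows $\Omega(c_n,v)$ increase to $\Opp(\xi)$ and $e^\xi=e_{c_n,\sigma}$ on $\Omega(c_n,v)$.
\end{lemma}

\begin{proof}
Choose $v$ and a chart $\varphi$ such that $\varphi(-v)=\xi$ and $\pr_\xi(\varphi(c_0))\subseteq e$. Let $\sigma$ be the edge at $v$ on the side to which $e$ points. Let $\tau$ be a translation towards $v$ and put $c_n=\varphi(\tau^{-n}c_0)$. The shadows increase by \eqref{markov eq}.

If $\eta\in\Omega(c_n,v)$, then the rays from any interior point of $c_n$ to $\xi$ and to $\eta$ form a geodesic line. So $\eta\in\Opp(\xi)$ and $e^\xi(\eta)=e_{c_n,\sigma}(\eta)$. Conversely, let $\eta\in\Opp(\xi)$. The ray through the barycenters of the $c_n$ shares a subray with a line from $\xi$ to $\eta$. Hence $\eta\in\Omega(c_n,v)$ for large $n$.
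\end{proof}

For a vertex $t$ of $T_\eta$, let $\lambda_t$ be the law of the end reached by the non-backtracking random walk from $t$. For an oriented edge $e$, let $\lambda_e$ be the same law for the walk whose first step is $e$. If $e=(t,t')$ and $\bar e=(t',t)$, then
\begin{equation}\label{tree eq}
\lambda_t=\frac{\lambda_e+(\deg t-1)\lambda_{\bar e}}{\deg t},\qquad
\lambda_{t'}\leq C\lambda_t,\qquad
\lambda_t=\frac{1}{\deg t}\sum_{t''\sim t}\lambda_{t''}.
\end{equation}

\begin{lemma}\label{disintegration lemma}
With $\sigma,v$ as above, $P_c^\sigma=\int\lambda_{e_{c,\sigma}(\eta)}\,dP_c^v(\eta)$.
\end{lemma}

\begin{proof}
Let $\varphi$ have law $P_c$, and let $\tau$ be a translation towards $v$. The point $\eta=\varphi(v)$ carries the same information as the restrictions of $\varphi$ to all the sets $D_n=\conv(c_0,\tau^nc_0)$. Fix $k\geq1$ and consider the $k$-th strip parallel to $v$ after the strip of $c_0$, on the side of $\sigma$. Choose a chamber $d$ in it whose interior is met by a ray from the interior of $c_0$ to an interior point of $\sigma$.

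Given $\varphi|_{D_n}$, the chamber $\varphi(d)$ is uniformly distributed among its possible values, because it determines $\varphi$ on $\conv(D_n\cup\{d\})$. These finite sets of values decrease with $n$. By compactness and martingale convergence, given $\eta$ the chamber $\varphi(d)$ is uniformly distributed on
$$F(\eta)=\{\varphi(d):\varphi(c_0)=c,\ \varphi(v)=\eta\}.$$

It remains to see that $\pr_\eta$ induces a bijection from $F(\eta)$ to the set of edges lying $k$ steps beyond $e_{c,\sigma}(\eta)$. It is onto, because every end beyond $e_{c,\sigma}(\eta)$ lies in $\Omega(c,\sigma)$. If two charts give the same edge, then they agree on $\tau^nd$ for large $n$. Any wall separating $c_0$ from $d$ has $\sigma$, and hence $\tau^nd$, on the side of $d$. So $d\in\conv(c_0,\tau^nd)$, and the two charts agree on $d$.
\end{proof}

Thus a Borel subset of $\Omega$ is null if and only if, for almost every $\eta\in\Omega_i$, its intersection with $\pi_i^{-1}(\eta)=\partial T_\eta$ is null for the measures $\lambda_t$.

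\begin{lemma}\label{dirac lemma}
Let $\omega\mapsto\beta_\omega$ be a measurable $\Gamma$-equivariant map from $\Omega$ to the probability measures on $\Omega$. Suppose that $\beta_\omega$ is supported on $\pi_i^{-1}(\pi_i(\omega))$ for almost every $\omega$. Then $\beta_\omega$ is the Dirac mass at $\omega$ for almost every $\omega$.
\end{lemma}

\begin{proof}
Fix an edge $\sigma$ of $\Sigma^\infty$ and a translation $\tau$ towards $\sigma$, and put
$$F(c)=\int\beta_\omega(\Omega(c,\sigma))\,dP_c^\sigma(\omega).$$
By \eqref{markov eq} we have $F\geq A_{\tau^n}F$, and by Lemma \ref{transport lemma} equality holds. As the diameters of the shadows tend to zero, $F(c)=\int\beta_\omega(\{\omega\})\,dP_c^\sigma(\omega)$. Hence, for almost every $\omega$, we have $\beta_\omega(U\setminus\{\omega\})=0$ for each of the countably many shadows $U$ containing $\omega$. These shadows cover $\pi_i^{-1}(\pi_i(\omega))$, since any two ends of a tree with degrees at least $3$ lie beyond a common oriented edge.
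\end{proof}

\subsection{Generalized polygons and colored trees}

The first lemma of this subsection is where irreducibility, that is $m\geq3$, is essential.

\begin{lemma}\label{polygon lemma}
Let $\eta\neq\eta'$ be vertices of $X^\infty$ of the same type. Let $\ell$ be a neighbor of $\eta$ not adjacent to $\eta'$, and $\ell'$ a neighbor of $\eta'$ not adjacent to $\eta$. There is a vertex $\xi$ opposite both $\eta$ and $\eta'$ such that $[\xi,\eta']\circ[\xi,\eta]^{-1}$ sends $\ell$ to $\ell'$.
\end{lemma}

\begin{proof}
We first find a path from $\ell$ to $\ell'$ of length $2k$, with $1\leq k\leq m-2$, such that the extended path $\eta,\ell,\dots,\ell',\eta'$ does not backtrack. The distance between $\ell$ and $\ell'$ is even and positive, which leaves three cases.
\begin{itemize}
\item The distance is $2$. By assumption the middle vertex is neither $\eta$ nor $\eta'$, so we take the geodesic.
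\item The distance is $m\in\{4,6\}$. There are at least three geodesics, with disjoint interiors. We take one that avoids $\eta$ and $\eta'$.
\item The distance is $4$ and $m=6$. Extend the geodesic by one edge at each end, with new endpoints different from $\eta$ and $\eta'$. The result is a geodesic, so it lies in a $12$-cycle. We take the other arc of this cycle from $\ell$ to $\ell'$, which has length $8$.
\end{itemize}
Now leave the midpoint of the path along a third edge, and walk without backtracking for a total of $m-1-k\geq1$ steps. Let $\xi$ be the last vertex and $\zeta$ the one before it. We obtain non-backtracking paths $\xi,\zeta,\dots,\ell,\eta$ and $\xi,\zeta,\dots,\ell',\eta'$ of length $m$. They are geodesics, since the girth is $2m$. So $\xi$ is opposite $\eta$ and $\eta'$, and the two perspectivities send $\zeta$ to $\ell$ and to $\ell'$.
\end{proof}

\begin{definition}\label{balanced def}
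Consider a coloring of the oriented edges of a tree, in which one distinguished color is called white. It is \emph{balanced} if:
\begin{enumerate}
\item the reverse of a white edge is white;
\item an edge with the same color as its reverse is white;
\item if the non-white edges issuing from a vertex all have the same color, then there are no such edges.
\end{enumerate}
\end{definition}

\begin{lemma}\label{color lemma}
Let $T$ be a locally finite tree with degrees at least $3$, with a balanced coloring. If the group $K$ of color-preserving automorphisms is transitive on $\partial T$, then every edge is white.
\end{lemma}

\begin{proof}
The group $K$ is closed. In a closed non-compact group that is transitive on $\partial T$, every vertex stabilizer is transitive on $\partial T$ \cite[Lemma 3.1.1]{BM}. A compact group fixes a vertex or the midpoint of an edge. In either case there is a vertex or midpoint $o$ whose stabilizer in $K$ is transitive on $\partial T$.

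If $o$ is a midpoint, then $K$ reverses its edge, so both orientations are white by (2). At every vertex, the edges pointing away from $o$ have a common color. Induction on the distance from $o$, using (1) and (3), shows that all edges are white.
\end{proof}

\section{A descent criterion for operators attached to panel trees}\label{descent sec}

In this section we fix $i\in\{1,2\}$, write $A=L^\infty(\Omega_i)$, and work with the following data:
\begin{itemize}
\item a von Neumann algebra $R$ with a $\Gamma$-action, containing $A$ equivariantly as a unital subalgebra of its center;
\item an equivariant, normal, unital, positive, $A$-linear map $\Psi:R\to L^\infty(\Omega)$.
\end{itemize}
Let $p\in R$ be the support projection of $\Psi$. It is $\Gamma$-invariant. We have $\Psi(x)=\Psi(pxp)$, and $\Psi(x^*x)=0$ if and only if $xp=0$.

An \emph{edge field} on a Borel set $B\subseteq\Omega_i$ is a choice of an oriented edge $e(\eta)=(t(\eta),t'(\eta))$ of $T_\eta$ for each $\eta\in B$, which agrees with some $e_{c,\sigma}$ on each part of a countable Borel partition of $B$. By Lemmas \ref{opposite lemma} and \ref{perspectivity lemma}, each $e^\xi$ is an edge field on a conull set. For an endpoint $t$ of an edge field on $B$, define $\Psi_t:R\to\one_BA$ by
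$$\Psi_t(x)(\eta)=\int\Psi(x)\,d\lambda_{t(\eta)}\qquad(\eta\in B).$$
By Lemma \ref{disintegration lemma}, this is a well-defined, normal, positive, $A$-linear map with support $\one_Bp$.

\begin{definition}
A \emph{coherent family} assigns to every edge field $e$, on any Borel set $B$, an element $r(e)\in\one_BpRp$ with $0\leq r(e)\leq C$, such that:
\begin{enumerate}
\item $\one_{B'}r(e)=\one_{B'}r(e')$ whenever $e=e'$ on the Borel set $B'$;
\item $r(\gamma e)=\gamma r(e)$ for all $\gamma\in\Gamma$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{descent thm}
Let $M\subseteq R$ be a $\Gamma$-invariant von Neumann subalgebra such that $M$ and $A$ generate $R$, and let $r$ be a coherent family. For every vertex $\xi$ of the type opposite to $i$ and every oriented edge $e$ of $T_\xi$, there is a positive $a\in M$ with
$$ap=pa=r(e^\xi).$$
\end{theorem}

\begin{proof}
Let $\sigma,v$ and $c_1,c_2,\dots$ be given by Lemma \ref{perspectivity lemma}, and let $\tau$ be a translation towards $v$. For a chamber $c$, put $r_c=r(e_{c,\sigma})$ and
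$$\psi_c(x)=\int\Psi_t(x)\,dP_c^v,$$
where $t$ is the origin of $e_{c,\sigma}$. This is a normal state on $R$ with support $\one_{\Omega(c,v)}p$. Define
$$V(c)=\min\big\{\psi_c\big((a-r_c)^2\big):a\in M,\ 0\leq a\leq C\big\}.$$
The minimum is attained, by weak-$*$ compactness and lower semicontinuity. The function $V$ is bounded and $\Gamma$-invariant. We claim that it vanishes.

By \eqref{markov eq}, \eqref{edge eq} and coherence, for every self-adjoint $b\in R$ and $n\geq1$,
\begin{equation}\label{splitting eq}
\psi_c\big((b-r_c)^2\big)=\frac{1}{q_{\tau^n}}\sum_{\delta(c,c')=\tau^n}\psi_{c'}\big((b-r_{c'})^2\big).
\end{equation}
Taking $b\in M$ gives $V\geq A_{\tau^n}V$. By Lemma \ref{transport lemma}, $V=A_{\tau^n}V$.

Consider the elements $b=\sum_Ua_U\one_U$, where $a_U\in M$ and $U$ runs over a finite clopen partition of $\Omega_i$. They form a directed union of $C^*$-algebras that is weakly dense in $R$. Fix $c$ and $\varepsilon>0$. By Kaplansky's density theorem there is such a $b$ with $0\leq b\leq C$ and $\psi_c((b-r_c)^2)<\varepsilon$. By functional calculus we may take $0\leq a_U\leq C$ for all $U$. For large $n$, Lemma \ref{density lemma} shows that each shadow $\Omega(c',v)$ in \eqref{splitting eq} lies in a single $U$. Then
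$$\psi_{c'}\big((b-r_{c'})^2\big)=\psi_{c'}\big((a_U-r_{c'})^2\big)\geq V(c').$$
Hence $V(c)=(A_{\tau^n}V)(c)<\varepsilon$, which proves the claim.

Applying the claim to $c_n$, we obtain $a_n\in M$ with $0\leq a_n\leq C$ and
$$\one_{\Omega(c_n,v)}\big(a_np-r(e^\xi)\big)=0.$$
These shadows increase to a conull set. So any weak-$*$ cluster point $a$ of $(a_n)$ satisfies $ap=r(e^\xi)$. Taking adjoints gives $pa=r(e^\xi)$.
\end{proof}

We now construct the coherent family that we will use. Sakai's linear Radon--Nikodym theorem \cite[Proposition 1.24.4]{Sakai} states that if $\psi'\leq C\psi$ are normal positive functionals on a von Neumann algebra, then there is $0\leq r\leq C$ with $\psi'(x)=\frac12\psi(rx+xr)$ for all $x$. If $\psi$ is faithful, then $r$ is the only self-adjoint solution, as one sees by taking $x$ to be the difference of two solutions.

Let $e=(t,t')$ be an edge field on $B$. By \eqref{tree eq}, $\Psi_{t'}\leq C\Psi_t$. Apply the theorem on $\one_BpRp$ to the integrals of these two maps against a measure in the harmonic class. Since $A$ is central and both maps are $A$-linear, we get a unique self-adjoint $r(e)\in\one_BpRp$ such that
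\begin{equation}\label{derivative eq}
\Psi_{t'}(x)=\tfrac12\Psi_t\big(r(e)x+xr(e)\big)\qquad(x\in R).
\end{equation}
We call $r(e)$ the \emph{derivative of $\Psi$ along $e$}. By uniqueness, the derivatives form a coherent family.

\begin{lemma}\label{derivative lemma}
Let $r$ be the family of derivatives of $\Psi$. Let $e$ be an edge field on $B$, and $z\leq\one_Bp$ a projection commuting with $r(e)$ and $r(\bar e)$.
\begin{enumerate}
\item If $zr(e)=z$, then $zr(\bar e)=z$.
\item If $zr(e)=zr(\bar e)$, then $zr(e)=z$.
\item If edge fields $e_1,\dots,e_k$ on $B$ list, for each $\eta\in B$, the edges issuing from a vertex of $T_\eta$ without repetition, then $\sum_jr(e_j)=k\one_Bp$.
\item If $r(e_{c,\sigma})=\one_{\Omega(c,v)}p$ for all $c$ and $\sigma$, then $\Psi(R)\subseteq A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $e=(t,t')$.

(1) Put $x=zr(\bar e)-z$. By \eqref{derivative eq} for $e$ and then for $\bar e$, we have $\Psi_{t'}(x)=\Psi_t(x)=\Psi_{t'}(r(\bar e)x)$. Thus $\Psi_{t'}(x^2)=0$ and $x=0$.

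(2) Put $x=zr(e)=zr(\bar e)$ and $y=x^2-z$. Then $\Psi_t(y)=\Psi_{t'}(xy)=\Psi_t(x^2y)$. Thus $\Psi_t(y^2)=0$, so $x^2=z$. As $x\geq0$, we get $x=z$.

(3) This follows from the last identity in \eqref{tree eq} and uniqueness.

(4) Let $x\in R$. For almost every $\eta$, the function $t\mapsto\int\Psi(x)\,d\lambda_t$ is constant on the vertices of $T_\eta$. By the first identity in \eqref{tree eq}, applied at both ends of an edge, $\int\Psi(x)\,d\lambda_e$ equals this constant for every oriented edge $e$. So $\Psi(x)$ is essentially constant on almost every fiber of $\pi_i$.
\end{proof}

\section{The Nevo--Zimmer theorem for groups acting on affine buildings}

\begin{proof}[Proof of Theorem \ref{main thm}]
Assume that $\Phi(M)\neq\mathbb{C}1$. By Lemma \ref{intersection lemma}, there is $i$ such that $\Phi(M)$ is not contained in $A=L^\infty(\Omega_i)$. Let $j$ be the other index.

\medskip
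\noindent\emph{Step 1: adjoining $A$.}
Since $L^\infty(\Omega)$ is commutative, $a\otimes f\mapsto\Phi(a)f$ defines a unital completely positive map from the $C^*$-tensor product $M\otimes A$ to $L^\infty(\Omega)\subseteq B(L^2(\Omega))$. Let $R$ be the von Neumann algebra generated by $M\otimes A$ in the minimal Stinespring dilation. Both $M$ and $A$ are represented normally and faithfully, $A$ is central, and $R$ has separable predual. Compression extends the map to a normal map $\Psi:R\to L^\infty(\Omega)$. The action on $M\otimes A$ and the Koopman representation on $L^2(\Omega)$ give a unitary representation of $\Gamma$ on the dilation space. So the action extends to $R$ and $\Psi$ is equivariant. We are in the setting of Section \ref{descent sec}. Let $p$ be the support of $\Psi$ and $r$ its family of derivatives.

Put
$$N=\{a\in M:ap=pa\}.$$
This is a $\Gamma$-invariant von Neumann subalgebra of $M$. As $\Phi$ is faithful, $a\mapsto ap$ is an isomorphism of $N$ onto $Np$. Let $Q\subseteq pRp$ be the von Neumann algebra generated by $Np$ and $Ap$. Write the centers of $Q$ and $Np$ as $L^\infty(Y)$ and $L^\infty(Y_0)$, for standard probability spaces with non-singular $\Gamma$-actions. The center of $Q$ contains the center of $Np$ and also $Ap\cong A$. These inclusions give equivariant maps
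$$\alpha:Y\to Y_0,\qquad\rho:Y\to\Omega_i.$$
The action on $Y_0$ is ergodic, because $M^\Gamma=\mathbb{C}1$.

An element $x\in Np$ has the same central support in $Np$ and in $Q$. Indeed, if $Q$ acts on $\mathcal{H}$, these supports are the projections onto the closed spans of $Nx\mathcal{H}$ and $Qx\mathcal{H}$, which coincide because $Ap$ is central. This observation plays the role of the reduction to commutative algebras in \cite{BH,BBH}.

\medskip
\noindent\emph{Step 2: coloring the trees.}
Let $\mathcal{D}$ be the countable set of pairs $u=(c,\sigma)$, where $c$ is a chamber and $\sigma$ an edge of $\Sigma^\infty$. Write $e_u=e_{c,\sigma}$, and $B_u=\Omega(c,v)$ for its domain. For any $\xi\in\Omega(c,-v)$, the field $e_u$ is the restriction to $B_u$ of some $e^\xi$. So Theorem \ref{descent thm} provides self-adjoint elements $a_u\in Np$ with
$$\one_{B_u}a_u=r(e_u).$$
Add a symbol $*$ to the index set and put $a_*=p$.

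For $u,u'\in\mathcal{D}\cup\{*\}$, let $Y_0(u,u')\subseteq Y_0$ be a Borel set representing the complement of the central support of $a_u-a_{u'}$. By Step 1, for every central projection $z$ of $Q$,
\begin{equation}\label{support eq}
za_u=za_{u'}\quad\Longleftrightarrow\quad z\leq\one_{Y_0(u,u')}\circ\alpha .
\end{equation}
For almost every $y_0\in Y_0$, the condition $y_0\in Y_0(u,u')$ therefore defines an equivalence relation on $\mathcal{D}\cup\{*\}$. We call its classes the \emph{$y_0$-colors}, and we call the class of $*$ white.

Let $y\in Y$ and $\eta=\rho(y)$. For each $u$ with $\eta\in B_u$, give the oriented edge $e_u(\eta)$ of $T_\eta$ the $\alpha(y)$-color of $u$. We claim that for almost every $y$ this is a well-defined balanced coloring.

To see that it is well defined, fix $u,u'$ and let $z$ be the indicator of the set of $y$ with $e_u(\rho(y))=e_{u'}(\rho(y))$. Coherence gives $za_u=za_{u'}$. By \eqref{support eq}, $u$ and $u'$ have the same color almost everywhere on this set. In the same way, conditions (1) and (2) of Definition \ref{balanced def} follow from parts (1) and (2) of Lemma \ref{derivative lemma}. For condition (3), fix $u_1,\dots,u_k$ and $1\leq l\leq k$. Let $z$ be the indicator of the set of $y$ such that the edges $e_{u_1}(\rho(y)),\dots,e_{u_k}(\rho(y))$ list the edges issuing from a vertex, the first $l$ share a color, and the rest are white. Lemma \ref{derivative lemma}(3) gives
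$$l\,za_{u_1}+(k-l)z=kz.$$
So $za_{u_1}=z$, and $u_1$ is white almost everywhere on this set. Only countably many null sets have been excluded, which proves the claim.

Let $Y'\subseteq Y$ be a conull set on which the claim holds. If all edges were white for almost every $y$, then \eqref{support eq} and Lemma \ref{derivative lemma}(4) would give $\Phi(M)\subseteq A$. Hence the set $Y''$ of those $y\in Y'$ whose coloring has a non-white edge has positive measure.

\medskip
\noindent\emph{Step 3: the fibers of $\alpha$.}
Let $y\in Y''$ and $\eta=\rho(y)$. Let $K$ be the group of automorphisms of $T_\eta$ that preserve the coloring of $y$. By Lemma \ref{color lemma}, $K$ is not transitive on the neighbors of $\eta$.

Suppose that $y'\in Y'$ satisfies $\alpha(y')=\alpha(y)$ and $\eta'=\rho(y')\neq\eta$. Color $T_{\eta'}$ using $y'$. For every $\xi$ opposite both $\eta$ and $\eta'$, the isomorphism
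$$h_\xi=[\xi,\eta']\circ[\xi,\eta]^{-1}:T_\eta\to T_{\eta'}$$
preserves colors. Indeed, for an oriented edge $e$ of $T_\xi$, Lemma \ref{perspectivity lemma} gives a single $u\in\mathcal{D}$ with $e^\xi(\eta)=e_u(\eta)$ and $e^\xi(\eta')=e_u(\eta')$. Both edges have the $\alpha(y)$-color of $u$.

So $K$ contains all the maps $h_{\xi'}^{-1}h_\xi$. By Lemma \ref{polygon lemma}, the neighbors of $\eta$ that are not adjacent to $\eta'$ lie in one $K$-orbit. Distinct vertices have at most one common neighbor, and $K$ is not transitive. Therefore $\eta$ and $\eta'$ do have a common neighbor $\zeta$, and it is the only neighbor of $\eta$ fixed by $K$. In particular, $\zeta$ does not depend on $y'$.

We have shown that $\rho(Y'\cap\alpha^{-1}(\alpha(y)))$ either is a single point or consists of neighbors of one vertex of $\Omega_j$.

\medskip
\noindent\emph{Step 4: the embedding.}
Disintegrate the measure on $Y$ over $Y_0$. Let $F(y_0)\subseteq\Omega_i$ be the closed support of the image under $\rho$ of the conditional measure at $y_0$. The classes of the conditional measures are equivariant, so $F$ is a measurable equivariant map. The set of neighbors of a vertex is closed. By Step 3 and the ergodicity of $Y_0$, there are two cases.

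In the first case, $F(y_0)$ is a single point for almost every $y_0$. Then $\rho$ factors through $\alpha$, which means that $Ap\subseteq Np$. Define $\iota:A\to N$ by $\iota(f)p=fp$. This is an equivariant, unital, normal embedding, and $\Phi(\iota(f))=\Psi(fp)=f$.

In the second case, for almost every $y_0$ the set $F(y_0)$ has at least two points, all adjacent to one vertex $\theta(y_0)\in\Omega_j$. This vertex is unique, so $\theta$ is measurable and equivariant. For a bounded Borel function $f$ on $\Omega_j$, define $\iota(f)\in N$ by $\iota(f)p=f\circ\theta$. The restriction of $\Phi\circ\iota$ to continuous functions is given by a measurable equivariant family of probability measures $\beta_\omega$ on $\Omega_j$:
$$\Phi(\iota(f))(\omega)=\int f\,d\beta_\omega .$$

Let $U\subseteq\Omega_i$ and $U'\subseteq\Omega_j$ be clopen sets with no edge between them. Since $\rho(y)$ is adjacent to $\theta(\alpha(y))$ for almost every $y$, we have $\one_U\iota(\one_{U'})p=0$, and so $\one_U\Phi(\iota(\one_{U'}))=0$. Hence $\beta_\omega$ is almost surely supported on the neighbors of $\pi_i(\omega)$, which we identify with $\pi_i^{-1}(\pi_i(\omega))$. By Lemma \ref{dirac lemma}, $\beta_\omega$ is the Dirac mass at $\pi_j(\omega)$.

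Thus $\Phi(\iota(f))=f$ for continuous $f$, and by normality for all bounded Borel $f$. As $\Phi$ is faithful, $\iota(f)=0$ exactly when $f$ vanishes almost everywhere. So $\iota$ induces the required embedding of $L^\infty(\Omega_j)$.
\end{proof}

\section{Stationary actions and factor theorems}

Both corollaries use the following fact.

\begin{lemma}\label{free lemma}
The action of $\Gamma$ on $\Omega_i$ is essentially free for $i=1,2$.
\end{lemma}

\begin{proof}
Suppose first that $g\in\Gamma$ fixes pointwise a non-empty open set $U$ of vertices of one type. The set of vertices adjacent to $U$ is open. Each of them has at least two neighbors in $U$, because the boundary of a panel tree has no isolated points, and so it is fixed by $g$. Repeating this, we see that $g$ fixes $X^\infty$. It then preserves every apartment and acts on it by a translation. By thickness it preserves every wall, so $g=1$.

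Now fix $L>0$, a vertex $v$ of $\Sigma^\infty$ of type $i$, and a translation $\tau$ towards $v$. Let $Z(c)\subseteq\Omega_i$ be the union of the fixed sets of those $g\neq1$ that move the barycenter of $c$ by at most $L$. This is a finite union of closed sets with empty interior. So $Z(c)$ does not contain $\Omega(c,v)$, and
$$F(c)=P_c^v(Z(c))<1.$$

Let $\delta(c,c')=\tau^n$. The ray from the barycenter of $c$ to a point of $\Omega(c',v)$ passes through the barycenter of $c'$. The displacement of $g$ does not increase along a ray to a fixed point of $g$. Hence $Z(c)\cap\Omega(c',v)\subseteq Z(c')$. This gives $F\leq A_{\tau^n}F$, and then Lemma \ref{transport lemma} gives
$$P_{c'}^v(Z(c))\leq F(c')=F(c)<1$$
for all such $c'$ and all $n$. By \eqref{density eq}, applied to the indicator of $Z(c)$, this forces $F(c)=0$. Since $L$ and $v$ were arbitrary, every $g\neq1$ has a null fixed set.
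\end{proof}

\begin{proof}[Proof of Corollary \ref{stationary coro}]
For $f\in L^\infty(Z,\chi)$, the function $\gamma\mapsto\int f\,d(\gamma\chi)$ is bounded and $\mu$-harmonic. So it is the Poisson transform of a unique $\Phi(f)\in L^\infty(\Omega)$. The map $\Phi$ is unital, positive and equivariant. It satisfies $\nu\circ\Phi=\chi$, so it is also faithful and normal. If its range is $\mathbb{C}1$, then $\chi$ is invariant. Otherwise Theorem \ref{main thm} gives an embedding $\iota$ with $\chi\circ\iota=\pi_{i*}\nu$, that is, a factor map. Freeness follows from Lemma \ref{free lemma}, and entropy does not increase under factor maps.
\end{proof}

\begin{proof}[Proof of Corollary \ref{factor coro}]
(1) Let $\{i,j\}=\{1,2\}$. The algebras $L^\infty(\Omega_i)$ and $L^\infty(\Omega_j)$ generate $L^\infty(\Omega)$. So Theorem \ref{descent thm}, with $R=L^\infty(\Omega)$ and $\Psi$ the identity, says that
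\begin{equation}\label{cross eq}
r(e^\xi)\in L^\infty(\Omega_j)
\end{equation}
for every coherent family $r$ in $L^\infty(\Omega)$ indexed by edge fields over $\Omega_i$. An invariant function $0\leq f\leq1$ gives the coherent family $r(e)=\one_Bf$. Hence $f\in L^\infty(\Omega_j)$ for both values of $j$, and $f$ is constant by Lemma \ref{intersection lemma}. Thus $\Gamma$ is ergodic on $\Omega$. Theorem \ref{main thm}, applied to inclusion maps, now shows that every invariant subalgebra other than $\mathbb{C}1$ contains $L^\infty(\Omega_1)$ or $L^\infty(\Omega_2)$.

It remains to treat an invariant subalgebra $M$ that strictly contains $L^\infty(\Omega_i)$. Let $r$ be the family of derivatives of the inclusion $M\to L^\infty(\Omega)$. It takes values in $M$ and is also a coherent family in $L^\infty(\Omega)$. By \eqref{cross eq}, each $r(e^\xi)$ lies in $M\cap L^\infty(\Omega_j)$. If all of these were constant, they would equal $1$, by \eqref{derivative eq} with $x=1$. Lemma \ref{derivative lemma}(4) would then give $M\subseteq L^\infty(\Omega_i)$. So $M\cap L^\infty(\Omega_j)\neq\mathbb{C}1$. By the previous paragraph and Lemma \ref{intersection lemma}, this intersection is all of $L^\infty(\Omega_j)$. Hence $M=L^\infty(\Omega)$.

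(2) We first show that every $g\neq1$ in $\Gamma$ has an infinite conjugacy class. Suppose not. Let $f(c)=1$ if all conjugates of $g$ move the barycenter of $c$ by at most $L$, and $f(c)=0$ otherwise. This function is $\Gamma$-invariant, and it is non-zero for large $L$. Let $\tau$ be a translation towards a vertex $v$. By \eqref{transport eq} and dominated convergence, there is a chamber $c$ such that $(A_{\tau^n}f)(c)$ does not tend to $0$. With positive $P_c$-probability we then have $f(\varphi(\tau^nc_0))=1$ for infinitely many $n$, and in this event $g$ fixes $\varphi(v)$. This contradicts Lemma \ref{free lemma}.

Next, let $x=\sum_gx_gu_g\in L^\infty(\Omega)\rtimes\Gamma$ commute with $L(\Gamma)$. The map $\omega\mapsto(|x_g(\omega)|)_{g\neq1}\in\ell^2(\Gamma\setminus\{1\})$ is equivariant for conjugation. By ergodicity it is either almost everywhere zero or almost everywhere non-zero. In the latter case, the set of $g\neq 1$ at which the maximum is attained defines an equivariant map from $\Omega$ to the countable set of finite subsets of $\Gamma\setminus\{1\}$. The spaces $\Omega_1,\Omega_2,\Omega$ have no atoms, by Lemma \ref{opposite lemma}, so this map is constant by part (1). This gives a non-trivial finite conjugacy class, which is impossible. Hence $x\in L^\infty(\Omega)^\Gamma=\mathbb{C}1$.

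Finally, let $L(\Gamma)\subseteq M\subseteq L^\infty(\Omega)\rtimes\Gamma$, and let $E$ be the canonical conditional expectation onto $L^\infty(\Omega)$. By what we have just shown, Theorem \ref{main thm} applies to the conjugation action on $M$ and to $\Phi=E|_M$. If $E(M)=\mathbb{C}1$, then all Fourier coefficients of elements of $M$ are scalars, so $M=L(\Gamma)$. Otherwise we get an embedding $\iota:L^\infty(\Omega_i)\to M$ with $E(\iota(f))=f$. Expanding gives
$$E\big((\iota(f)-f)^*(\iota(f)-f)\big)=0,$$
so $\iota(f)=f$. Thus $M$ contains $L^\infty(\Omega_i)\rtimes\Gamma$.

For an extension of essentially free non-singular actions of a countable group, Suzuki \cite[Theorem 3.6]{Suz} proved that every von Neumann algebra between the two crossed products is the crossed product of an intermediate invariant subalgebra. By Lemma \ref{free lemma} this applies to $\pi_i:\Omega\to\Omega_i$. By part (1), $M$ is $L^\infty(\Omega_i)\rtimes\Gamma$ or $L^\infty(\Omega)\rtimes\Gamma$.
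\end{proof}

\end{document}
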